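# Faber's Gorenstein conjecture holds in each fixed degree for large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faber conjectured that the pairings $R^k(\mathcal M_g)\times R^{g-2-k}(\mathcal M_g)\to\mathbb Q$ are perfect. Pixton recently found a counterexample in genus 25. We prove that for every $k$ the pairing is perfect for all sufficiently large $g$. For $k=1$ we prove this in every genus, so $R^{g-3}(\mathcal M_g)$ is always one-dimensional.

## 1. Introduction

Let $R^*(\mathcal M_g)$ be the subring of the rational Chow ring of $\mathcal M_g$ generated by the classes $\kappa_i$. Let $p(k)$ be the number of partitions of $k$. For positive integers $\mu_1,\dots,\mu_m$ put
$$[\mu]=\sum_{w\in S_m}\ \prod_{c\text{ a cycle of }w}\kappa_{\sum_{i\in c}\mu_i}.$$

Looijenga [L] and Faber [F2] proved that $R^{>g-2}=0$ and $R^{g-2}\cong\mathbb Q$. Faber's intersection number formula says that an isomorphism $\epsilon:R^{g-2}\to\mathbb Q$ is given by
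$$\epsilon[\mu]=\frac{(2g-3+m)!}{(2g-3)!\,\prod_i(2\mu_i+1)!!}.\tag{1}$$
It was proved in [GP, Gi] and has been reproved several times, for example by Buryak–Shadrin [BS] and Garcia-Failde–Zagier [GZ].

Formula (1) computes the pairings
$$R^k(\mathcal M_g)\times R^{g-2-k}(\mathcal M_g)\to\mathbb Q,\qquad(\alpha,\beta)\mapsto\epsilon(\alpha\beta).\tag{2}$$
Faber's *Gorenstein conjecture* [F1] says that these are perfect, so that (1) determines the whole ring.

**Previous results.**

- Faber verified the conjecture for $g\le23$. Pixton [P] disproved it for $g=25$, $k=11$.
- There are no relations in degrees $k\le g/3$ [Bo], so $\dim R^k=p(k)$ there.
- Near the top degree, the best upper bound I know is due to Pandharipande, Pixton and Zvonkine [PPZ, Theorem 6]. It bounds $\dim R^{g-2-k}$ by the number of partitions of $g-2-k$ into at most $k+1$ parts, which grows like $g^k$. For $k=1$ they obtain $\dim R^{g-3}\le1+\lfloor(g-3)/2\rfloor$, and note that the expected value is $1$.

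To my knowledge, $k=0$ was the only $k$ for which (2) was known to be perfect for infinitely many $g$.

**Theorem A.** *For every $k\ge0$ there is $g_0(k)$ such that the pairing (2) is perfect for all $g\ge g_0(k)$, and*
$$\dim R^{g-2-k}(\mathcal M_g)=p(k).$$

**Theorem B.** *For every $g\ge3$ we have $\dim R^{g-3}(\mathcal M_g)=1$, and (2) is perfect for $k=1$.*

The main work is the upper bound on the dimension. The lower bound comes from the following result.

**Theorem C.** *For $0\le2k\le g-2$, the rank of (2) is at least the number of partitions of $k$ into at most $g-2-2k$ parts. In particular, the rank is $p(k)$ if $g\ge3k+2$.*

For $k\ge2$ our proof gives no explicit value of $g_0(k)$. Pixton's example shows that $g_0(11)>25$.

**Method.** We evaluate a linear functional on $R^{g-2-k}$ on double ramification cycles. This gives a polynomial of degree $2g$ in $k+2$ variables that satisfies a functional equation (§3). We solve the equation directly for $k=1$ (§4). For general $k$ and large $g$, we show that solutions are controlled by symmetric polynomials of degree $k-s$ in $s$ variables, for $0\le s\le k$ (§§5–6). These form a space of dimension $p(k)$.

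The use of theta relations follows Randal-Williams [RW], Yin [Y] and [CGJZ]. The functional equation is a linear form of Buryak's commutation relation [Bu], and we derive it by his argument. It describes first-order integrable deformations of the Hopf hierarchy $v_t=\phi(v)v'$. Our use of a normal form and of a singular primitive is modelled on [DLYZ] and [LZ].

## 2. Proof of Theorem C

Extend $\epsilon$ by zero to the other degrees. For $f=1+\sum_{i\ge1}f_iz^i$, the exponential formula gives
$$\mathsf K(f):=\sum_{m\ge0}\frac{(-1)^m}{m!}\sum_{\mu_1,\dots,\mu_m\ge1}f_{\mu_1}\cdots f_{\mu_m}[\mu]=\exp\Big(-\sum_i\kappa_i\,[z^i]\log f\Big).$$
Hence $\mathsf K(f\tilde f)=\mathsf K(f)\mathsf K(\tilde f)$. Let $\mathsf B$ be the linear map $z^i\mapsto z^i/(2i+1)!!$. Formula (1) says that
$$\epsilon\,\mathsf K(f)=[z^{g-2}]\,(\mathsf Bf)^{2-2g}.$$

Put $t_i=f_i/(2i+1)!!$, with $t_0=1$, and define
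$$q_j=\frac{(2j+1)!!\;\mathsf B(z^jf)}{z^j\,\mathsf Bf}=\frac{\sum_lc_l(j)\,t_lz^l}{\sum_lt_lz^l},\qquad c_l(j)=\frac{(2l+1)!!}{(2j+3)(2j+5)\cdots(2j+2l+1)}.$$
Note that $q_0=1$. Expand $\epsilon\,\mathsf K(f\tilde f)$ in the coefficients of $\tilde f$. For $|\nu|=g-2-k$, this shows that $\epsilon(\mathsf K(f)[\nu])$ is a nonzero multiple of $[z^k](\mathsf Bf)^{2-2g}\prod_iq_{\nu_i}$. So the rank of (2) is at least the dimension of the space of polynomials
$$[z^k]\,(\mathsf Bf)^{2-2g}\,Q(q_1,q_2,\dots)\in\mathbb Q[t_1,t_2,\dots],\tag{3}$$
where $Q$ is homogeneous of degree $g-2-k$ for $\deg q_j=j$.

For $i\ge1$ define, in degree $i+1$,
$$Q_i=\sum_{j=0}^{i+1}\gamma_j\,q_j\,q_1^{\,i+1-j},\qquad\gamma_j=(-1)^j\binom{i+1}{j}\prod_{l=1}^{i-1}(2j+2l+1).$$
An $(i+1)$-st difference kills polynomials of degree at most $i$. Therefore $\sum\gamma_j=\sum j\gamma_j=0$, and $\sum\gamma_jc_l(j)=0$ for $l<i$. On the other hand,
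$$\sum_j\gamma_jc_i(j)=(2i+1)!!\int_0^1s^{2i}(1-s^2)^{i+1}\,ds\ne0.$$
So, as a series in the $t_l$, $Q_i$ has no constant term. Its linear term is a nonzero multiple of $t_iz^i$, plus $O(z^{i+1})$.

Let $\mu$ be a partition of $k$ with $m\le g-2-2k$ parts, and take $Q=q_1^{\,g-2-2k-m}\prod_iQ_{\mu_i}$. Then (3) is a nonzero multiple of $t_{\mu_1}\cdots t_{\mu_m}$, plus monomials with more than $m$ factors. These polynomials are linearly independent. ∎

## 3. The functional equation

Let $H_n=\{a\in\mathbb Q^n:\sum a_i=0\}$, and write $a_S=\sum_{i\in S}a_i$. For a symmetric polynomial $h$ on $\mathbb Q^n$ or on $H_n$, put
$$(\xi_mh)(a_1,\dots,a_{n+m})=\sum_{|S|=m+1}a_S\;h\big(a_S,(a_j)_{j\notin S}\big).$$
Let $Z_{g,k}$ be the space of symmetric homogeneous polynomials $h$ of degree $2g$ on $H_{k+2}$ such that:

- **(Z1)** $h$ is divisible by each $a_i^2$.
- **(Z2)** For every $m\ge2$ there is a symmetric homogeneous polynomial $h_m$ of degree $2g$ on $H_{k+1+m}$ with $\xi_mh=\xi_1h_m$.

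**Proposition 1.** *For $0\le k\le g-2$, the dual of $R^{g-2-k}(\mathcal M_g)$ embeds in $Z_{g,k}$.*

*Proof.* Let $\mathcal C^n$ be the $n$-th fibre power of the universal curve. Write $\pi_*$ for pushforward to $\mathcal M_g$. Let $K_i$ be the canonical class of the $i$-th factor and $\Delta_{ij}$ the diagonal, with the convention $\Delta_{ii}=-K_i$. For $a\in H_n$ put
$$\theta(a)=-\tfrac12\sum_{i,j}a_ia_j\Delta_{ij},\qquad E=E_n(a)=\frac{\theta(a)^g}{g!},\qquad\Psi_i=\sum_ja_j\Delta_{ij}.$$

We use the following theorem, which goes back to Deninger–Murre and Hain; see [CGJZ, Theorems 6 and 7]. For integral $a$, the class $\theta(a)$ is the pullback of the normalized theta divisor under $(x_i)\mapsto\mathcal O(\sum a_ix_i)$, and $\theta(a)^{g+1}=0$ in the Chow ring. (The statement there descends to $\mathcal C^n$ along the proper birational map $\mathcal M^{rt}_{g,n}\to\mathcal C^n$ from the space of curves with rational tails.)

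This is a polynomial identity on $H_n$. Differentiating it gives
$$(\Psi_i-\Psi_j)E=0.\tag{4}$$
Note also that $E_n$ restricts on $\Delta_{ij}$ to $E_{n-1}$, with $a_i$ and $a_j$ replaced by their sum, and that $E_1=0$.

We send a functional $\ell$ to $h=\ell(\pi_*E_{k+2})$.

*Injectivity.* Add a point $0$ with $a_0=0$. Multiply $(\Psi_0-\Psi_i)E=0$ by $K_0$ and integrate out that point. This gives $\sum_ja_jK_jE=(2g-2)\Psi_iE$. Combining it with $n\Psi_iE=\sum_j\Psi_jE$, we get
$$a_iK_iE=\Big(\sum_{j\ne i}a_j\Delta_{ij}-\frac1{2g-2+n}\sum_{j<l}(a_j+a_l)\Delta_{jl}\Big)E.\tag{5}$$

Let $W\subset R^*(\mathcal M_g)$ be the span of the coefficients of all the $\pi_*E_n$. We claim that $\pi_*(\beta E_n)$ has coefficients in $W$ for every monomial $\beta$ in the $K_i$ and the diagonals.

We use induction on $\deg\beta$, and may assume $n\ge2$. If $\beta$ contains a diagonal, restrict to it. If $\beta$ contains $K_i$, then (5) and the previous case give $a_i\,\pi_*(\beta E_n)\equiv0$ modulo $W$. We may cancel $a_i$, which is a nonzero polynomial on $H_n$. This proves the claim.

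Taking $\beta=K_0^{j+1}$ and $a_0=0$ shows that $W$ is an ideal. If all $a_i$ are nonzero integers, the map $C^g\to\operatorname{Jac}C$ is generically finite, so $\pi_*E_g$ is a nonzero scalar. Hence $W=R^*(\mathcal M_g)$, and $\ell\mapsto h$ is injective.

*Property (Z1).* Replace $(a_1,\dots,a_{n-1},0)$ by $(a_1-t,a_2,\dots,a_{n-1},t)$. At $t=0$, the class $E$ is pulled back from $\mathcal C^{n-1}$, and its $t$-derivative is $(\Psi_1-\Psi_n)\theta^{g-1}/(g-1)!$. Here $\theta$ and $\Psi_1$ are pulled back, and $\Psi_n$ has degree zero on the fibres. So both classes push forward to zero.

*Property (Z2).* Work on $\mathcal M^{rt}_{g,n+2}$ with $n=k+2+m$ and two extra points $0,0'$ of multiplicity zero. Let $B_S$ be the divisor where the points of $S$ lie on a rational tail. The pullback of $\Delta_{ij}$ is $\sum_{S\ni i,j}B_S$, so (4) gives
$$\sum_{\emptyset\ne S\subset\{1,\dots,n\}}a_S\,\big(B_{S\cup\{0\}}-B_{S\cup\{0'\}}\big)\,E=0.$$
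Multiply by $\psi_0^m\psi_{0'}$ and apply $\pi_*$. The integral of $\psi^j$ over the tail $\overline{\mathcal M}_{0,|S|+2}$ is $1$ if $|S|=j+1$, and $0$ otherwise. We obtain
$$\xi_mG_1=\xi_1G_m,\qquad G_m=\pi_*(\psi_0^mE_{k+1+m})\in R^{g-2-k}(\mathcal M_g).$$
The dilaton equation gives $G_1=(2g+k)\,\pi_*E_{k+2}$. Now apply $\ell$. ∎

## 4. Proof of Theorem B

Let $Y_n$ be the ring of translation-invariant polynomials in $y_1,\dots,y_n$. Put $y_{ij}=y_i-y_j$ and $\delta_n=\prod_{i<j}y_{ij}$.

The ring $Y_n$ acts on polynomials on $H_n$ by $y_i=\partial/\partial a_i$. This gives a perfect pairing in each degree. Under this pairing, $a_i$ is adjoint to $\partial_i=\partial/\partial y_i$, and merging variables is adjoint to restricting to a diagonal. The kernel of a homogeneous $q\in Y_n$ is the annihilator of the ideal $(q)$. Since $(\delta_n^c)=\bigcap(y_{ij}^c)$, we have
$$\ker\delta_n^c=\sum_{i<j}\ker y_{ij}^c.\tag{6}$$

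Let $h\in Z_{g,1}$. For symmetric homogeneous $F\in Y_5$ put
$$d_1F=\sum_{i=1}^4\partial_i\big[F(y_i,y_1,y_2,y_3,y_4)\big],\qquad d_2F=\sum_{i=1}^3\partial_i\big[F(y_i,y_i,y_1,y_2,y_3)\big].$$
Up to nonzero constants, $d_1$ and $d_2$ are the adjoints of $\xi_1$ and $\xi_2$. By (Z2), if $d_1F=0$ then $h$ is orthogonal to $d_2F$.

It is enough for $d_1F$ to vanish on $y_1=y_2$. In that case, put
$$F'=\sum_{i=1}^5\Big(y_i-\tfrac14\sum_{j\ne i}y_j\Big)\,(d_1F)\big((y_j)_{j\ne i}\big).$$
Then $d_2F'=0$, and Euler's identity gives $d_1F'=2(\deg F+2)\,d_1F$. So we can subtract a multiple of $F'$ from $F$ to make $d_1F$ zero.

Now let $S\in Y_3$ be symmetric and homogeneous, and put $\varphi=\delta_3^4S$. For $\{i,j,l\}=\{1,2,3\}$ put $\varphi_{ii}=\partial_j\partial_l\varphi$ and $\varphi_{ij}=\partial_l^2\varphi$. Let $L_1,L_2,L_3$ be the Lagrange basis polynomials for the nodes $y_1,y_2,y_3$, and set
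$$G(y;u,u')=\delta_3^{-2}\sum_{i,j}\varphi_{ij}\,L_i(u)L_j(u').$$

Each $\delta_3^{-2}\varphi_{ij}$ is a polynomial, and it is divisible by $y_{12}$ if $i,j\in\{1,2\}$. So $G$ has at most a simple pole along $y_1=y_2$. Being symmetric in $y$, it has no pole there. Thus $G$ is a polynomial.

Put $F=\sum_{|I|=3}\delta_3(y_I)^2\,G(y_I;y_{I^c})\in Y_5$. Then
$$F(y_i,y_i,y_1,y_2,y_3)=3\varphi_{ii},\qquad F(y_i,y_j,y_1,y_2,y_3)=4\varphi_{ij}\quad(i\ne j).$$
Hence $d_2F=9\,\partial_1\partial_2\partial_3\varphi$, and
$$(d_1F)(y_1,y_1,y_2,y_3)=4(\partial_1\varphi_{11}+\partial_2\varphi_{12}+\partial_3\varphi_{13})=4\,\partial_2\partial_3(\partial_1+\partial_2+\partial_3)\varphi=0.$$

So $a_1a_2a_3h$ is orthogonal to $\delta_3^4S$ for every symmetric $S$. This means $\delta_3^4(a_1a_2a_3h)=0$.

In degree $2g+3$, the kernel of $y_{12}^4$ is spanned by the polynomials $(a_1-a_2)^ja_3^{2g+3-j}$ with $j\le3$. Apply (6) and symmetrize. Writing $s_j=\sum_ia_i^j$, we find that $h$ is a combination of $s_{2g+3}/(a_1a_2a_3)$ and $s_{2g}$. Since $h(1,-1,0)=0$, it is a multiple of
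$$\frac{s_{2g+3}}{a_1a_2a_3}-\frac{2g+3}{2}\,s_{2g}.$$

By Proposition 1, $\dim R^{g-3}\le1$. For $g\ge4$, formula (1) gives $\epsilon(\kappa_1\kappa_{g-3})=\epsilon[1,g-3]-\epsilon[g-2]>0$. For $g=3$ it gives $\epsilon(\kappa_1)\ne0$. ∎

## 5. Symbols

By Proposition 1, Theorem C and the trivial bound $\dim R^k\le p(k)$, Theorem A follows from the next statement.

**Theorem 2.** *For fixed $k$ and all sufficiently large $g$, we have $\dim Z_{g,k}\le p(k)$.*

As in §4, a polynomial on $H_n$ can be viewed as a distribution on configurations of $n$ points on a line. We will filter such distributions by the number of distinct points in their support. This filtration becomes meaningful as $g\to\infty$.

### 5.1. Passing to the limit

Suppose that $\dim Z_{g,k}>p(k)$ for an infinite set of $g$, and fix a nonprincipal ultrafilter on this set. Let $\mathbb K$ be the corresponding ultrapower of $\mathbb Q$, and let $\mathbf g\in\mathbb K$ be the class of the sequence $(g)$. Then $2\mathbf g\notin\mathbb Z$.

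For $d\in\mathbb Z$, let $\mathcal H_n^d$ be the ultraproduct of the spaces of homogeneous polynomials of degree $2g+d$ on $H_n$. Its elements are sequences of such polynomials, identified when they agree for almost all $g$. Put $\mathcal H_n=\bigoplus_d\mathcal H_n^d$. Note that $\mathcal H_1=0$ and $\dim_{\mathbb K}\mathcal H_2^d=1$.

The operators $a_i$ and $y_{ij}$ act on $\mathcal H_n$. The Euler operator $\mathsf d=\sum_{i<n}y_{in}a_i$ acts on $\mathcal H_n^d$ as $2\mathbf g+d+n-1$. So $\mathsf d$ and $\mathsf d-1$ are invertible. In particular:

**(E)** *In any graded quotient module of $\mathcal H_n$, an element killed by all the $a_i$ is zero.*

The ultraproduct $\mathbf Z\subset\mathcal H_{k+2}^0$ of the spaces $Z_{g,k}$ has dimension greater than $p(k)$ over $\mathbb K$. We will show that $\dim\mathbf Z\le p(k)$.

### 5.2. The filtration

For a set partition $\mathcal P=\{S_1,\dots,S_r\}$ of $\{1,\dots,n\}$, let $\Gamma_{\mathcal P}\subset\mathcal H_n$ be the span of the elements
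$$u(a_{S_1},\dots,a_{S_r})\,q(a),\qquad u\in\mathcal H_r,\quad q\in\mathbb Q[a_1,\dots,a_n].$$

Choose representatives $s_i\in S_i$, and call the other variables $a_j$ *free*. The block sums and the free variables are coordinates on $H_n$. So $\Gamma_{\mathcal P}$ is the space of polynomials in the free variables with coefficients in $\mathcal H_r$. In these coordinates:

- for free $j\in S_i$, the operator $y_{js_i}$ acts as $\partial/\partial a_j$;
- the operator $y_{s_is_l}$ acts as $y_{il}$ on the coefficients.

In particular, $y_{jl}$ is locally nilpotent on $\Gamma_{\mathcal P}$ when $j$ and $l$ lie in the same block.

Put $F_r\mathcal H_n=\sum_{|\mathcal P|\le r}\Gamma_{\mathcal P}$ and $\overline{\mathcal H}_r=\mathcal H_r/F_{r-1}\mathcal H_r$. Then $F_1\mathcal H_n=0$ and $F_n\mathcal H_n=\mathcal H_n$.

**Lemma 3.**

(a) *$F_{r-1}\mathcal H_r$ consists of the elements killed by some power of $\delta_r$.*

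(b) *$F_r\mathcal H_n/F_{r-1}\mathcal H_n=\bigoplus_{|\mathcal P|=r}\overline{\mathcal H}_r[\text{free variables of }\mathcal P]$.*

*Proof.* Part (a) follows from (6), applied for each $g$.

For (b), the natural map from right to left is well defined and surjective. Suppose that $\sum x_{\mathcal P}\in F_{r-1}$ with $x_{\mathcal P}\in\Gamma_{\mathcal P}$, and fix $\mathcal P$. Let $q$ be the product of the $y_{jl}$ with $j,l$ in different blocks of $\mathcal P$. Every other partition with at most $r$ blocks joins such a pair. So a power of $q$ kills all the other terms, and hence kills $x_{\mathcal P}$.

On $\Gamma_{\mathcal P}$, each factor of $q$ differs from the corresponding operator on coefficients by a commuting, locally nilpotent operator. So a power of $\delta_r$ kills the coefficients of $x_{\mathcal P}$. Now apply (a). ∎

### 5.3. The symbol map

Let $A=\mathbb Q[v,v',v'',\dots]$, with the derivation $Dv^{(s)}=v^{(s+1)}$. For $\phi\in\mathbb Q[x]$, let $\xi_\phi$ be the derivation of $A$ that commutes with $D$ and sends $v$ to $\phi(v)v'$. These derivations commute with one another, because $\xi_\phi\xi_{\tilde\phi}v=D(\phi(v)\tilde\phi(v)v')$.

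We use the Gelfand–Dikii correspondence between the degree $n$ part of $A$ and symmetric polynomials in $a_1,\dots,a_n$. It substitutes $v^{(s)}=\sum_jt_ja_j^s$ and takes the coefficient of $t_1\cdots t_n$. Operators correspond as follows.

| On $A$ | On a symmetric polynomial $q$ |
|---|---|
| $D$ | multiplication by the sum of the variables |
| multiplication by $v^m/m!$ | $\sum_{\#S=m}q((a_j)_{j\notin S})$ |
| $\partial/\partial v$ and $\partial/\partial v'$ | value and first derivative at $0$ in the last variable |
| $\xi_\phi$ with $\phi=x^m/m!$ | $\xi_m$ |

So we also have commuting operators $\xi_\phi$ on $\mathcal L=\bigoplus_n\mathcal H_n^{S_n}$.

The derivations $\rho_\phi=\xi_\phi-\phi(v)D$ of $A$ kill $v$, and expanding their commutator shows that they commute. They have the form
$$\rho_\phi=\sum_{s\ge1}\phi^{(s)}(v)\,\rho_s,$$
where $\rho_s$ is a derivation of $\mathbb Q[v',v'',\dots]$ that kills $v^{(j)}$ for $j<s$. We have
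$$\rho_1v'=(v')^2,\qquad\rho_1v^{(j)}=(j+1)v'v^{(j)}+\sum_{l=2}^{j-1}\binom jl v^{(l)}v^{(j+1-l)}\quad(j\ge2).\tag{7}$$

Put $M_r=\overline{\mathcal H}_r\otimes_{\mathbb Q}A^{\otimes r}$. Write $v_i,v_i',\dots$ and $\rho_{s,i}$ for the variables and derivations of the $i$-th factor.

Let $h\in F_r\mathcal L$ have $n$ variables. For each composition $n=n_1+\dots+n_r$, choose an ordered set partition with these block sizes, and choose representatives. The corresponding component of $h$ in Lemma 3(b) is symmetric in the $n_i-1$ free variables of each block. It therefore defines an element of $M_r$, which does not depend on the choices because $h$ is symmetric.

The *symbol* $\sigma_r(h)\in M_r$ is the sum of these elements over all compositions. It is $S_r$-invariant, and the kernel of $\sigma_r$ is $F_{r-1}\mathcal L$.

Define the following operators on $M_r$:
$$\nabla_\phi=\sum_i\Big(\phi(v_i)a_i+\sum_{s\ge1}\phi^{(s)}(v_i)\rho_{s,i}\Big),\qquad\nabla=\nabla_x=\sum_i(v_ia_i+\rho_{1,i}),$$
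$$T=\sum_i\frac{\partial}{\partial v_i},\qquad\Lambda=\sum_i\Big(y_{ir}\frac{\partial}{\partial v_i}+\frac{\partial}{\partial v_i'}\Big).$$
The $\nabla_\phi$ commute with one another, and with multiplication by the $a_i$ and the $v_i$. The operator $T$ commutes with $\Lambda$, and with $\nabla$ because $\sum a_i=0$.

**Lemma 4.**

(a) *$\xi_\phi$ preserves $F_r\mathcal L$, and $\sigma_r\xi_\phi=\nabla_\phi\sigma_r$.*

(b) *If $h\in F_r\mathcal L$ satisfies (Z1), then $T\sigma_r(h)=\Lambda\sigma_r(h)=0$.*

(c) *The space $N_r=\sigma_r(F_r\mathcal L)\cap\ker T$ is stable under $\nabla$ and $\Lambda$.*

*Proof.* (a) Substituting $a_S$ for a variable sends each $\Gamma_{\mathcal P'}$ into some $\Gamma_{\mathcal P}$ with the same number of blocks, where $S$ lies inside one block. So only subsets $S$ of a block $S_i$ contribute to a given component of $\xi_mh$.

Those with $s_i\notin S$ give $\xi_m$ acting on the $i$-th factor $A$. If $s_i\in S$, then $a_S$ is the block sum minus the free variables in $S_i\setminus S$. These terms give $(v_i^m/m!)(a_i-D)$, with $D$ acting on the $i$-th factor. The total is $\nabla_\phi$ for $\phi=x^m/m!$.

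(b) Let $\operatorname{res}:\mathcal H_n\to\mathcal H_{n-1}$ set $a_n=0$. It preserves $F_r$, and it sends the terms in which $\{n\}$ is a block into $F_{r-1}$. The remaining terms come from adding $n$ to a block $S_i$. Hence $\sigma_r(\operatorname{res}h)=T\sigma_r(h)$.

On the term with $n\in S_i$, the operator $y_{ns_r}=y_{ns_i}+y_{s_is_r}$ acts as $\partial/\partial a_n+y_{ir}$. So the component of $\operatorname{res}(y_{nj}h)$ at an ordered partition with $s_r=j$ is the corresponding part of $\Lambda\sigma_r(h)$. Under (Z1), both $\operatorname{res}h$ and $\operatorname{res}(y_{nj}h)$ vanish.

(c) Stability under $\nabla$ follows from (a). Suppose that $T\sigma_r(h)=0$. Then $\operatorname{res}h\in F_{r-1}$, so $\operatorname{res}(y_{nj}h)$ is independent of $j<n$ modulo $F_{r-1}$. Its average over $j$ lies in $F_r\mathcal L$ and has symbol $\Lambda\sigma_r(h)$. ∎

**Lemma 5.** *The operator $\Lambda\nabla$, and hence $\nabla$, is injective on $M_r$ and on $M_r/N_r$.*

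*Proof.* Use the coordinates $v_r$ and $w_i=v_i-v_r$ for $i<r$. By (7),
$$\Omega:=[\Lambda,\nabla]=\mathsf d+\sum_{i<r}w_i\frac{\partial}{\partial w_i}+\sum_i\sum_{s\ge1}(s+1)\,v_i^{(s)}\frac{\partial}{\partial v_i^{(s)}}.$$
This operator is diagonalizable, with eigenvalues in $2\mathbf g+\mathbb Z$. We have $[\Omega,\nabla]=2\nabla$ and $[\Omega,\Lambda]=-2\Lambda$, and $\Lambda$ is locally nilpotent. All of this passes to $M_r/N_r$.

The kernel of $\Lambda\nabla$ is spanned by eigenvectors of $\Omega$. Let $X\ne0$ have eigenvalue $\omega$, and choose $m$ with $\Lambda^mX\ne0=\Lambda^{m+1}X$. Then
$$\Lambda^{m+1}\nabla X=(m+1)(\omega-m)\,\Lambda^mX\ne0.\qquad∎$$

### 5.4. Simplices

For $r\ge2$, let $U_r\subset\overline{\mathcal H}_r$ be the common kernel of $a_2,\dots,a_{r-1}$. Let $S'$ be the group of permutations of $\{2,\dots,r-1\}$, and let $\iota$ be the reversal $i\mapsto r+1-i$. Define
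$$\chi_r^d=\frac1{(2g+d)!}\int_{0=\tau_1<\tau_2<\dots<\tau_r=1}\Big(\sum_ia_i\tau_i\Big)^{2g+d}d\tau_2\cdots d\tau_{r-1}\ \in\mathcal H_r^d.$$
The substitution $\tau\mapsto1-\tau$ gives $\iota\chi_r^d=(-1)^d\chi_r^d$. Integrating in $\tau_i$ gives, for $1<i<r$,
$$a_i\chi_r^d=\chi_{r-1}^{d+1}(\dots,a_i+a_{i+1},\dots)-\chi_{r-1}^{d+1}(\dots,a_{i-1}+a_i,\dots).\tag{8}$$

**Lemma 6.** *The elements $w\chi_r^d$, for $w\in S'$, form a basis of $U_r^d$. The map $a_r=-a_1:U_r^d\to U_r^{d+1}$ is bijective.*

*Proof.* These elements lie in $U_r$ by (8).

*Independence.* Suppose that $\delta_r^c$ kills $\sum\gamma_w\,w\chi_r^d$. Apply $\delta_r^c$ times a homogeneous $q\in Y_r$ and the power of $y_{r1}$ that brings the degree to $2g+d$. This gives $\sum_w\gamma_w\int_w\delta_r^cq=0$, where the integrals run over $(r-2)!$ disjoint open simplices. By the Weierstrass approximation theorem, these functionals of $q$ are independent over $\mathbb Q$, and hence over $\mathbb K$. So all $\gamma_w$ vanish.

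*Spanning.* It suffices to prove $\dim U_r^d\le(r-2)\dim U_{r-1}^{d+1}$ for $r\ge3$. Let $u\in\mathcal H_r^d$ represent an element of $U_r$, so that $a_2u\in F_{r-1}$. For $j\ne2$, the component of $a_2u$ at the partition joining $2$ and $j$ lies in $\overline{\mathcal H}_{r-1}[a_2]$. Let $u_j$ be its constant term.

The element $u_j$ depends only on the class of $u$. It lies in $U_{r-1}^{d+1}$, because the construction commutes with $a_3,\dots,a_{r-1}$. Setting $a_2=0$ in $a_2u$ gives $\sum_ju_j=0$.

It remains to show that the $u_j$ determine the class of $u$. If they all vanish, we can change $u$ by an element of $F_{r-1}$ so that these components of $a_2u$ vanish entirely. Then a power of $\prod_{i<j,\ i,j\ne2}y_{ij}$ kills $a_2u$. This operator commutes with $a_2$, which is injective on $\mathcal H_r$. So it kills $u$, and $u\in F_{r-1}$ by Lemma 3(a).

Finally, $a_r$ is injective on $U_r$ by (E), and the dimensions agree. ∎

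## 6. Proof of Theorem 2

Fix $r$ with $2\le r\le k+2$. Let $h\in\mathbf Z\cap F_r$ and $\sigma=\sigma_r(h)$. We will attach to $h$, linearly, a symmetric polynomial $P\in\mathbb K[v_2,\dots,v_{r-1}]$. It will be homogeneous of degree $k+2-r$, and will vanish only if $h\in F_{r-1}$.

By (Z2) there are elements $c_\phi\in\mathcal L$, linear in $\phi\in\mathbb Q[x]$, with
$$c_x=h,\qquad\xi_\phi h=\xi_xc_\phi.$$
Since $\nabla$ is injective on $M_{r'}$ for every $r'>r$, all $c_\phi$ lie in $F_r$. Thus
$$\nabla_\phi\sigma=\nabla\sigma_r(c_\phi).\tag{9}$$

### Step 1. A primitive with poles

Let $\mathcal O$ be the ring $\mathbb Q[v_1,\dots,v_r]$ with all differences $v_i-v_j$ inverted. Let $M_r'$ be the corresponding localization of $M_r$. The operator $\nabla$ is still injective on $M_r'$. Extend $\phi\mapsto\nabla_\phi$ linearly over $\mathcal O$. By (9), $\nabla_\phi\sigma\in\nabla M_r'$ for all $\phi\in\mathcal O[x]$.

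Let $J$ bound the orders of the derivatives $v_i^{(s)}$ occurring in $\sigma$. By the Chinese remainder theorem, there is $\phi_i\in\mathcal O[x]$ congruent to $1$ modulo $(x-v_i)^{J+1}$ and to $0$ modulo $(x-v_j)^{J+1}$ for all $j\ne i$. Then $\nabla_{\phi_i}\sigma=a_i\sigma$.

So $a_i\sigma=\nabla X_i$ for some $X_i\in M_r'$. Injectivity of $\nabla$ gives $a_iX_j=a_jX_i$. Put
$$X=\mathsf d^{-1}\sum_{i<r}y_{ir}X_i.$$
For $j<r$ we have $a_j\sum_iy_{ir}X_i=(\mathsf d-1)X_j$ and $a_j\mathsf d^{-1}=(\mathsf d-1)^{-1}a_j$. Hence $a_jX=X_j$, and so $a_j(\nabla X-\sigma)=0$. By (E), and then by (9) and injectivity,
$$\nabla X=\sigma,\qquad\nabla_\phi X=\sigma_r(c_\phi)\in M_r\quad\text{for all }\phi\in\mathbb Q[x].\tag{10}$$

The element $X$ is determined by $\sigma$. It is therefore $S_r$-invariant and killed by $T$.

### Step 2. The poles are simple

Put $z=v_r-v_1$. Suppose that
$$X=z^{-m}(\eta+z\eta_1+\cdots),\qquad m\ge1,\quad\eta\ne0,$$
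with coefficients rational in $v_1,\dots,v_{r-1}$. By (10), $\nabla_\phi X$ is regular along $z=0$ whenever $\phi$ has coefficients in the local ring of that divisor.

Let $I$ be one of the sets $\{1,r\},\{2\},\dots,\{r-1\}$, and put $\rho_I=\sum_{i\in I}\rho_{1,i}$. Over this local ring there is a polynomial $\phi_I$ that equals $1$ to high order at the $v_i$ with $i\in I$, and vanishes to high order at the other $v_i$. Using $\phi_I$ and $(x-v_{\min I})\phi_I$, we see that the following elements are regular along $z=0$:
$$a_iX\ \text{ and }\ \rho_{1,i}X\quad(1<i<r),\qquad\qquad(za_r+\rho_{\{1,r\}})X.\tag{11}$$
Hence $\eta$ is killed by $a_2,\dots,a_{r-1}$ and by $\rho=\sum_i\rho_{1,i}$.

We claim that $\eta$ involves no derivatives $v_i^{(s)}$ with $s\ge1$. Fix $i$, and let $(v_i')^e\zeta$ be the top term of $\eta$ in $v_i'$. By (7), the coefficient of $(v_i')^{e+1}$ in $\rho\eta$ is
$$\Big(e+\sum_{s\ge2}(s+1)\,v_i^{(s)}\frac{\partial}{\partial v_i^{(s)}}\Big)\zeta.$$
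This vanishes only if $e=0$ and $\zeta=\eta$ involves no derivatives of $v_i$. The claim follows.

If $m\ge2$, then (11) also gives $a_r\eta=-\rho_{\{1,r\}}\eta_1$. Every term on the right involves a derivative, and no term on the left does. So $a_r\eta=0$, and (E) gives $\eta=0$, a contradiction. Thus $m=1$.

### Step 3. The polynomial $P$

Let $\eta=(zX)|_{z=0}$ be the residue, now allowed to be zero. Its coefficients lie in $U_r$.

By symmetry, the residue of $X$ along $v_i=v_j$ is killed by every $a_l$ with $l\ne i,j$. So $a_1a_rX$ has no pole except along $z=0$. It follows that $a_r^2\eta$ is polynomial in $v_1,\dots,v_{r-1}$. By Lemma 6, so is $\eta$.

The module $M_r'$ has two gradings. The *degree* is the total degree in all the variables $v_i^{(s)}$, $s\ge0$. The *weight* is $d$ on $\overline{\mathcal H}_r^d$ and $s$ on $v_i^{(s)}$. The operator $\nabla$ raises both by one, and $\sigma$ has degree $k+2-r$ and weight $0$. So $\eta$ has degree $k+2-r$ and weight $-1$.

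By Lemma 6 and $S'$-invariance,
$$a_r\eta=\sum_{w\in S'}w(\chi_r^0\,\Phi)$$
for a unique $\Phi\in\mathbb K[v_1,\dots,v_{r-1}]$. Since $TX=0$, we can write
$$\Phi=P(v_2-v_1,\dots,v_{r-1}-v_1),$$
where $P$ is homogeneous of degree $k+2-r$.

The reversal $\iota$ fixes $X$ and $\chi_r^0$. It changes the sign of $z$, and the sign of $a_r$ on $U_r$. Therefore **$P$ is invariant under reversing its variables.**

Suppose that $P=0$. By symmetry $X$ then has no poles at all, so $X\in M_r$. Lemma 4(b) gives $\Lambda\nabla X=\Lambda\sigma=0$. By Lemma 5, $X=0$. Thus $\sigma=0$ and $h\in F_{r-1}$.

### Step 4. $P$ is symmetric

We may assume $r\ge4$. We subtract an explicit model with the same residue, and examine the equation one step lower in the filtration.

Define a linear map $\langle\ \rangle:\mathcal H_r[v_1,\dots,v_r]\to F_r\mathcal L$ by
$$\Big\langle u\prod_i\frac{v_i^{n_i-1}}{(n_i-1)!}\Big\rangle=\sum_{(S_1,\dots,S_r)}u(a_{S_1},\dots,a_{S_r}).$$
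The sum is over ordered set partitions of $\{1,\dots,\sum n_i\}$ with $|S_i|=n_i$. Write $\operatorname{Sym}=\sum_{w\in S_r}w$. For a polynomial $q(v_1,\dots,v_r)$ put
$$\mathsf m_iq=\frac{d}{dv}\int_0^v\!\!\int_0^vq\;dv_i\,dv_{i+1}.$$
This is a polynomial in $r-1$ variables, with $v$ in position $i$, and it is divisible by $v$. The following identities are immediate on monomials:
$$\sigma_r\langle Y\rangle=\operatorname{Sym}Y,\qquad\xi_\phi\langle Y\rangle=\Big\langle\sum_i\phi(v_i)a_iY\Big\rangle,\qquad\big\langle u(\dots,a_i+a_{i+1},\dots)\,q\big\rangle=\langle u\;\mathsf m_iq\rangle.\tag{12}$$

*Subtracting the model.* Write $\phi[v_1,v_r]=(\phi(v_r)-\phi(v_1))/z$. Let $\chi'\in U_r^{-1}$ satisfy $a_r\chi'=\chi_r^0$, and put
$$b_\phi=\tfrac12\big\langle\chi_r^0\;\phi[v_1,v_r]\;\Phi\big\rangle,\qquad X_0=\tfrac12\operatorname{Sym}(\chi'\Phi/z).$$
Then $\nabla_\phi X_0=\sigma_r(b_\phi)$. The elements $X_0$ and $X$ have the same residues, so $X-X_0\in M_r$.

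Moreover $\nabla(X-X_0)=\sigma_r(h-b_x)$ lies in $N_r$. By Lemma 5, $X-X_0=\sigma_r(\beta)$ for some $\beta\in F_r\mathcal L$. By (10), the elements $c'_\phi=c_\phi-b_\phi-\xi_\phi\beta$ lie in $F_{r-1}\mathcal L$. They satisfy
$$\xi_xc'_\phi-\xi_\phi c'_x=\xi_\phi b_x-\xi_xb_\phi.\tag{13}$$

*The error term.* Put $\tilde\phi(v)=\phi(v)-\phi(v_1)-(v-v_1)\,\phi[v_1,v_r]$. It vanishes at $v=v_1$ and at $v=v_r$. By (12), (8) and $\sum a_i=0$, the right side of (13) equals
$$\tfrac12\Big\langle\sum_{1<i<r}\tilde\phi(v_i)\,a_i\chi_r^0\,\Phi\Big\rangle=\tfrac12\big\langle\chi_{r-1}^1\Theta_\phi\big\rangle,\qquad\Theta_\phi=\sum_{i=1}^{r-1}\mathsf m_i\Big(\big(\tilde\phi(v_i)-\tilde\phi(v_{i+1})\big)\Phi\Big).$$

From now on we work with $r-1$ points, whose variables we call $u_1,\dots,u_{r-1}$. Let $\chi''\in U_{r-1}^0$ satisfy $a_{r-1}\chi''=\chi_{r-1}^1$. Then $\iota\chi''=\chi''$. Put
$$L_\phi=\tfrac12\operatorname{Sym}\frac{\chi''\,\Theta_\phi}{u_{r-1}-u_1}.$$
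Applying $\sigma_{r-1}$ to (13) gives
$$\nabla\big(\sigma_{r-1}(c'_\phi)-L_\phi\big)=\nabla_\phi\,\sigma_{r-1}(c'_x).\tag{14}$$

Expand the residue of $L_\phi$ along $u_1=u_{r-1}$ in the basis $w\chi''$. The coefficient of $\chi''$ is $\frac12(\Theta_\phi-\iota\Theta_\phi)$.

Now set $u_1=u_{r-1}=0$. The terms $i=1$ and $i=r-1$ of $\Theta_\phi$ then vanish. Since $P$ is reversal-invariant, $\iota$ sends the $i$-th term to minus the $(r-i)$-th term. So on this locus the coefficient of $\chi''$ equals $\Theta_\phi$.

*The obstruction.* Extend both sides of (14) linearly over $\mathbb Q[u]$ to all $\phi\in\mathbb Q[u][x]$. Choose $J'\ge1$ bounding the orders of the derivatives in $\sigma_{r-1}(c'_x)$. If $\phi$ is divisible by $\prod_i(x-u_i)^{J'+1}$, the right side of (14) vanishes. By injectivity of $\nabla$, the element $L_\phi$ then has no poles.

Specialize to a rational point $u=(0,u_2,\dots,u_{r-2},0)$. We obtain $\Theta_\phi(u)=0$ for every $\phi\in\mathbb Q[x]$ divisible by $\prod_i(x-u_i)^{J'+1}$. For such $\phi$ we have $\tilde\phi=\phi$ in the surviving terms, and $\phi(u_i)=0$. The equation becomes
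$$\sum_{i=2}^{r-2}\int_0^{u_i}\phi(x)\,\alpha_i(x)\,dx=0,\tag{15}$$
where
$$\alpha_i(x)=P(u_2,\dots,u_{i-1},x,u_i,u_{i+1},\dots,u_{r-2})-P(u_2,\dots,u_{i-1},u_i,x,u_{i+1},\dots,u_{r-2}).$$

By expanding in a $\mathbb Q$-basis of $\mathbb K$, we may assume in (15) that $P$ has rational coefficients. Fix $i$, and choose $u_2,\dots,u_{r-2}$ positive, with $u_i$ strictly the largest. Just to the left of $u_i$, only the $i$-th integral contributes. The Weierstrass theorem therefore forces $\alpha_i=0$.

Such points $u$ are Zariski dense. So $P$ is invariant under every adjacent transposition, and hence is symmetric.

### Conclusion

Put $s=r-2$. We have embedded $(\mathbf Z\cap F_r)/(\mathbf Z\cap F_{r-1})$ in the space of symmetric polynomials of degree $k-s$ in $s$ variables. The dimension of that space is the number of partitions of $k$ into exactly $s$ parts.

Summing over $0\le s\le k$ gives $\dim\mathbf Z\le p(k)$. This contradicts §5.1, and proves Theorem 2 and Theorem A. ∎

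## 7. Consequences

In the first two statements, assume that $g\ge g_0(k)$, or that $k=1$ and $g\ge3$.

1. **Chow and cohomology agree.** The cycle class map is injective on $R^{g-2-k}(\mathcal M_g)$. Indeed, $\epsilon$ is a Hodge integral and factors through cohomology (see [P, §§1–2]). So a homologically trivial class lies in the kernel of (2), which is zero.

2. **The Faber–Zagier relations are complete in degree $g-2-k$.** Section 3 uses only the standard product and pushforward rules and the relation $\theta^{g+1}=0$. That relation follows from Pixton's 3-spin relations [CJ, §6]. These form a system of ideals closed under pushforward, and they restrict on $\mathcal M_g$ to the Faber–Zagier relations. So Proposition 1 and our upper bounds also hold for the quotient of $\mathbb Q[\kappa_1,\kappa_2,\dots]$ by the Faber–Zagier relations.

3. **The lower half of the ring is asymptotically free.** By Erdős–Lehner [EL], almost all partitions of $k$ have fewer than $\sqrt k\log k$ parts. So Theorem C gives $\dim R^k(\mathcal M_g)=(1-o(1))\,p(k)$ as $g\to\infty$, uniformly for $k\le g/2-\sqrt g\log g$.
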